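\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\acts}{\curvearrowright}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\bar x}
\newcommand{\by}{\bar y}
\newcommand{\bz}{\bar z}
\newcommand{\bw}{\bar w}
\newcommand{\gp}[3]{\langle #1|#2\rangle_{#3}}
\newcommand{\md}{\operatorname{mid}}

\title{Injective groups, convex bicombings, and relative hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Osajda and Valiunas proved that a finitely generated group hyperbolic relative to Helly subgroups is Helly. We show that \emph{arbitrary} actions of the parabolic subgroups on Helly graphs, or on injective metric spaces, extend isometrically to an action of the whole group on a space of the same kind. The extension preserves properness and coboundedness and, for proper actions, local compactness. In particular, a relatively hyperbolic group is injective if and only if its parabolic subgroups are. We also prove a combination theorem for convex geodesic bicombings. It shows that every group hyperbolic relative to finitely generated virtually abelian subgroups acts geometrically on a finite-dimensional space with an equivariant consistent convex bicombing. On the way we answer, for proper spaces, a question of Descombes and Lang: a proper metric space with a conical bicombing has a consistent convex one.
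\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A metric space is \emph{injective} if every family of closed balls $B(x_i,r_i)$ with $d(x_i,x_j)\le r_i+r_j$ has a common point. A connected graph, identified with its vertex set, is \emph{Helly} if the same holds for integer radii. All spaces below are non-empty and all actions are isometric. An action $G\acts X$ is \emph{proper} if the sets $\{g\in G\mid d(x,gx)\le R\}$ are finite. It is \emph{geometric} if it is proper and cobounded and $X$ is a proper metric space. A group is \emph{injective} (respectively, \emph{Helly}) if it has a geometric action on an injective space (respectively, a Helly graph). It is \emph{coarsely injective} if it has a proper cobounded action on an injective space.

Let $H_1,\dots,H_m\le G$, and let $H_j$ act on $Y_j$. We say that an action $G\acts X$ \emph{extends} these actions if the following hold: $X$ contains an $H_j$-equivariant isometric copy of each $Y_j$; the translates $gY_j$ corresponding to distinct pairs $(j,gH_j)$ are disjoint; and the complement of their union lies in a bounded neighbourhood of a $G$-orbit. Our main results are the following.

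\begin{thm}[Extension of Injective and Helly Actions]\label{thm:main}
Let $G$ be hyperbolic relative to $\{H_1,\dots,H_m\}$, and let each $H_j$ act on an injective space (respectively, a Helly graph) $Y_j$. Then these actions extend to an action of $G$ on an injective space (respectively, a Helly graph) $X$ with the following properties.
\begin{enumerate}
\item If the actions $H_j\acts Y_j$ are cobounded, then so is $G\acts X$.
\item If the actions $H_j\acts Y_j$ are proper, then so is $G\acts X$.
\item If the actions $H_j\acts Y_j$ and the spaces $Y_j$ are proper, then $X$ is proper. If moreover the $Y_j$ are injective spaces of finite topological dimension, then so is $X$.
\end{enumerate}
\end{thm}

\begin{thm}[Injectivity of Relatively Hyperbolic Groups]\label{thm:injective}
Let $G$ be hyperbolic relative to $\{H_1,\dots,H_m\}$. Then $G$ is (coarsely) injective if and only if $H_1,\dots,H_m$ are (coarsely) injective.
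\end{thm}

Hyperbolic groups are injective by a theorem of Lang \cite{lang}, and Helly by \cite{ccgho}. The closest earlier result is that of Osajda and Valiunas \cite[Theorem~1.1]{ov}: a finitely generated group hyperbolic relative to Helly subgroups is Helly. It is recovered by applying Theorem~\ref{thm:main} to geometric actions on Helly graphs. In that case we obtain in addition that the given graphs embed isometrically, whereas in \cite{ov} they are first replaced by Vietoris--Rips graphs. Osajda and Valiunas also prove a version for coarsely Helly groups, which we do not consider.

In \cite{ov}, local finiteness comes from Lang's stable interval condition, which is a tool for graphs. Injective groups cannot be reduced to the Helly case, since Hughes and Valiunas \cite[Corollary~D]{hv} found an injective group that is not Helly. Every group hyperbolic relative to their example is injective by Theorem~\ref{thm:injective}, and none is Helly, by \cite[Theorem~1.3]{ov}. The general problem of extending actions was studied by Abbott, Hume and Osin \cite{aho}. They extend any action of a hyperbolically embedded subgroup, with the given space embedded quasi-isometrically, and show that hyperbolicity is preserved. Injectivity is not a quasi-isometry invariant and needs finer control of the metric.

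\medskip

An important consequence of Hellyness is the existence of a convex geodesic bicombing. Recall that a \emph{bicombing} $\sigma$ on $X$ is a choice of a constant speed geodesic $\sigma_{xy}\colon[0,1]\to X$ from $x$ to $y$ for all $x,y\in X$. It is \emph{conical} if
\[
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y'),
\]
and \emph{convex} if the left hand side is a convex function of $t$. It is \emph{reversible} if $\sigma_{xy}(t)=\sigma_{yx}(1-t)$, and \emph{consistent} if subsegments of chosen geodesics are, after affine reparametrisation, chosen geodesics. A consistent conical bicombing is convex. We obtain such bicombings without assuming that the parabolic subgroups are Helly or injective. Below, $E(B)$ denotes the injective hull of $B$.

\begin{thm}[Bicombings for Relatively Hyperbolic Groups]\label{thm:bicombing}
Let $G$ be hyperbolic relative to $\{H_1,\dots,H_m\}$. Suppose that each $H_j$ acts properly and coboundedly on a complete space $B_j$ with an equivariant conical bicombing. Then $G$ acts properly and coboundedly on a complete space with an equivariant, reversible, consistent, convex bicombing. This space is proper (respectively, proper and finite-dimensional) if all the hulls $E(B_j)$ are.

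In particular, if the $H_j$ are finitely generated and virtually abelian, then $G$ acts geometrically on a finite-dimensional space with such a bicombing.
\end{thm}

For abelian $H_j$ the last statement follows from \cite{ov}. Many virtually abelian groups, such as the $(3,3,3)$ triangle group, are not Helly \cite{hoda}, and then neither is $G$. The first statement applies whenever each $H_j$ is CAT(0) or, by \cite{hhp} and \cite[Proposition~3.8]{lang}, hierarchically hyperbolic. For general CAT(0) parabolic subgroups we do not know whether the space can be made proper. One cannot ask for it to be CAT(0): according to the recent preprint \cite{openai}, this fails already for hyperbolic groups.

Consistency in Theorem~\ref{thm:bicombing} comes from a general construction, which also gives the following.

\begin{thm}[Conical to Consistent]\label{thm:consistent}
A proper metric space with a conical bicombing has a reversible, consistent, convex bicombing. The latter is equivariant under all isometries preserving the former.
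\end{thm}

Descombes and Lang \cite{dl} showed that such a space has a convex bicombing, proved consistency in finite combinatorial dimension, and left the general case open. Basso \cite[Theorem~1.4]{basso} constructed a consistent bicombing that is convex on pairs of geodesics of equal length, and recorded the existence statement above as an open problem.

\medskip

Theorems~\ref{thm:main}--\ref{thm:bicombing} rest on the following description of an injective hull. Given actions $H_j\acts B_j$, let $Z$ be the disjoint union of $G$ and one copy of $B_j$ for each coset of $H_j$. Spaces assembled from such copies appear in \cite{aho,ov}, where they carry path metrics. We instead define the metric by an explicit formula, in the spirit of Sisto's distance formula \cite{sisto}. It is chosen so that distances split \emph{exactly} across a copy of $B_j$.

\begin{thm}[Structure of the Hull]\label{thm:hull}
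Let $G$ be hyperbolic relative to $\{H_1,\dots,H_m\}$, and let each $H_j$ act on a metric space $B_j$. There is a $G$-invariant metric on $Z$, integer-valued if the metrics of the $B_j$ are, such that $G\acts E(Z)$ extends the actions $H_j\acts E(B_j)$. If the actions $H_j\acts B_j$ are proper, then so is $G\acts E(Z)$, and every bounded subset of $E(Z)$ embeds isometrically in an $\ell^\infty$-product of finitely many copies of $\R,E(B_1),\dots,E(B_m)$.
\end{thm}

The metric on $Z$ is constructed in Section~\ref{sec:prelim}, and Theorem~\ref{thm:hull} is proved in Section~\ref{sec:hull}. We deduce Theorems~\ref{thm:main} and~\ref{thm:injective} in Section~\ref{sec:inj}. Section~\ref{sec:bicombings} contains the proofs of Theorems~\ref{thm:bicombing} and~\ref{thm:consistent}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and hyperbolicity}

In a metric space we write $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. For vertices of a connected graph $K$ we instead write $|ab|$ for the distance and $\gp abc$ for the Gromov product. Let $I(a,b)$ be the set of vertices lying on geodesics from $a$ to $b$. For $u\ne a$, let $N_u(a)$ be the set of neighbours of $u$ in $I(u,a)$. If $K$ is hyperbolic, there is an integer $\delta\ge1$ such that:
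\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} if $\alpha,\beta$ are geodesics from $c$ to $a,b$, and $k\le\gp abc$ is a non-negative integer, then $|\alpha(k)\beta(k)|\le\delta$;
\item\label{H2} $\gp abc\ge\min\{\gp aec,\gp ebc\}-\delta$ for all vertices $a,b,c,e$.
\end{enumerate}

\subsection{Relatively hyperbolic groups}

Let $\mathcal H=\bigsqcup_jH_j$. By \cite[Proposition~4.28]{dgo}, $G$ is hyperbolic relative to $\{H_1,\dots,H_m\}$ if and only if there is a finite symmetric set $S\subseteq G$ with two properties. First, the Cayley graph $\operatorname{Cay}(G,S\sqcup\mathcal H)$ is connected and hyperbolic. Second, for all $j$ and $n$, only finitely many $h\in H_j$ are joined to the identity by a path of length at most $n$ that uses no $H_j$-labelled edge with endpoints in $H_j$.

Fix such data, and write $o$ for the identity of $G$. From now on $K$ is the \emph{coned-off Cayley graph}. Its vertex set is $V=G\sqcup\bigsqcup_jG/H_j$, and its edges, all of length $1$, join $g$ to $gs$ for $s\in S\setminus\{o\}$ and to the \emph{cone vertices} $gH_j$. No two cone vertices are adjacent. The graph $K$ is quasi-isometric to $\operatorname{Cay}(G,S\sqcup\mathcal H)$, so it is hyperbolic, and we fix $\delta$ as above. The next lemma is a standard form of bounded coset penetration.

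\begin{lem}\label{lem:bgi}
There is a finite set $\Lambda\subseteq G$ with the following property. If $a,b\in V$ are joined by a geodesic missing a cone vertex $u$, then $p^{-1}q\in\Lambda$ for all $p\in N_u(a)$ and $q\in N_u(b)$. In particular, $N_u(a)$ is finite.
\end{lem}

\begin{proof}
It suffices to join $p$ to $q$ by a path of length at most $8\delta+2$ missing $u$. Indeed, translating it by $p^{-1}$ gives a path as in the second property above.

Let $\alpha,\beta$ be geodesics from $u$ to $a,b$ through $p,q$, and let $\gamma$ be a geodesic from $a$ to $b$ missing $u$. If $\gp abu\ge\delta+1$, then by \ref{H1} there is a path of length at most $\delta$ from $\alpha(\delta+1)$ to $\beta(\delta+1)$. It misses $u$, and we are done. Otherwise put $a'=\alpha(\min\{\delta+1,|ua|\})$. Either $a'=a$, or $|ua'|=\delta+1$ and $|aa'|<\gp uba$. In both cases a path of length at most $\delta$ missing $u$ joins $a'$ to a vertex $a''\in\gamma$. Define $b',b''$ likewise. Then $|a''b''|\le4\delta+2$, and the path through $p,a',a'',b'',b',q$ is as required.
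\end{proof}

\subsection{Injective hulls}

For a metric space $Z$, let $\Delta(Z)$ be the set of functions $f\colon Z\to\R$ with $f(x)+f(y)\ge d(x,y)$ for all $x,y$. The \emph{injective hull} $E(Z)$ is the set of pointwise minimal elements of $\Delta(Z)$, with the supremum metric. It is due to Isbell and Dress. Isometries of $Z$ act on it by precomposition.

\begin{thm}[see {\cite[Section~3]{lang}}]\label{thm:lang}
Let $Z$ be a metric space.
\begin{enumerate}
\item A function $f$ lies in $E(Z)$ if and only if $f(x)=\sup_y(d(x,y)-f(y))$ for all $x$. Such functions are $1$-Lipschitz.
\item The space $E(Z)$ is injective, hence complete and geodesic. The map $z\mapsto d(z,\cdot)$ embeds $Z$ isometrically in $E(Z)$, with $d(f,z)=f(z)$. It is onto if $Z$ is injective.
\item Every isometric embedding of $Z$ in an injective space extends to an isometric embedding of $E(Z)$.
\item There is a map $\mathfrak p\colon\Delta(Z)\to E(Z)$ with $\mathfrak p(f)\le f$ that does not increase supremum distances and commutes with the isometries of $Z$.
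\end{enumerate}
\end{thm}

For $f,f'\in E(Z)$ we have
\begin{equation}\label{eq:dist}
d(f,f')=\sup_x\big(f(x)-f'(x)\big)=\sup_{x,y}\big(d(x,y)-f(y)-f'(x)\big).
\end{equation}
The second equality is (i), and the first follows because the last expression is symmetric in $f$ and $f'$.

\begin{thm}[{\cite[Section~6]{ccgho}, based on \cite[Theorem~1.1]{lang}}]\label{thm:hellyproper}
The injective hull of a locally finite Helly graph is proper.
\end{thm}

\subsection{The space $Z$}\label{ssec:Z}

Let each $H_j$ act on a metric space $B_j$, and fix $b_j\in B_j$. Put
\[
Z=G\sqcup\bigsqcup_j(G\times B_j)/{\sim},\qquad (gh,b)\sim(g,hb)\ \text{ for }h\in H_j.
\]
The group $G$ acts on $Z$ on the left. We divide $Z$ into \emph{pieces} $B_u$, $u\in V$. For $g\in G$ let $B_g=\{g\}$. For $u=gH_j$ let $B_u=\{[g,b]\mid b\in B_j\}$, with the metric of $B_j$, and put $\iota_u(p)=[p,b_j]\in B_u$ for $p\in gH_j$. We write $\bx=u$ if $x\in B_u$.

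The \emph{projection} of $x\in Z$ to $B_u$ is the finite non-empty set
\[
\pi_u(x)=\begin{cases}\{x\}&\text{if }\bx=u,\\ \iota_u(N_u(\bx))&\text{if $\bx\ne u$ and $u$ is a cone vertex},\\ B_u&\text{if }u\in G.\end{cases}
\]
Set $d_u(x,y)=\max\{d(p,q)\mid p\in\pi_u(x),\,q\in\pi_u(y)\}$. This function is symmetric, satisfies the triangle inequality, and vanishes if $u\in G$. If $v\ne u$, then $\pi_u$ is constant on $B_v$, so we may write $\pi_u(v)$ and $d_u(v,y)$.

Fix an integer $\kappa\ge1$ with $d(b_j,hb_j)\le\kappa$ for all $j$ and all $h\in\Lambda\cap H_j$. For $t\ge0$ define
\[
F(t)=\min\big\{t+16\kappa,\ \max\{0,2t-4\kappa\}\big\},\qquad\text{and put}\quad F_u(x,y)=F(d_u(x,y)).
\]
The function $F$ is non-decreasing and $2$-Lipschitz. It vanishes exactly on $[0,2\kappa]$ and equals $t+16\kappa$ for $t\ge20\kappa$. Moreover,
\begin{equation}\label{eq:F}
t-2\kappa\le F(t)\le t+16\kappa,\qquad F(s+t)\le F(s)+F(t)+4\kappa.
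\end{equation}
The last inequality follows from the first two if the minimum defining $F(s)$ or $F(t)$ is attained by its first entry. Otherwise it follows by comparing second entries.

Part (iii) of the next lemma is akin to the properties of separating cosets in \cite{ho} and to the strong projection axioms of \cite{bbfs}.

\begin{lem}[Projections]\label{lem:proj}
Let $x,y,z\in Z$.
\begin{enumerate}
\item We have $d_u(x,x)\le\kappa$. If $d_u(x,y)>\kappa$, then $u$ lies on every geodesic from $\bx$ to $\by$.
\item If $w$ lies on every geodesic from $\bx$ to $\by$ and $u\in I(\bx,w)\setminus\{w\}$, then $\pi_u(y)=\pi_u(w)$.
\item For all but at most three vertices $u$, one of the numbers $F_u(x,y)$, $F_u(y,z)$, $F_u(z,x)$ is zero and the other two are equal.
\end{enumerate}
\end{lem}

We call the remaining vertices in (iii) \emph{exceptional} for $x,y,z$.

\begin{proof}
Part (i) follows from Lemma~\ref{lem:bgi} and the choice of $\kappa$. In (ii), any geodesic from $u$ to $\by$ is a terminal segment of a geodesic from $\bx$ to $\by$, and so passes through $w$. Hence $N_u(\by)=N_u(w)$.

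For (iii), let $V_x$ be the set of $u$ with $d_u(x,y)>\kappa$ and $d_u(x,z)>\kappa$, and define $V_y,V_z$ symmetrically. If $F_u(x,y)>0$, then $d_u(x,y)>2\kappa$, so $u\in V_x\cup V_y$. Thus all three numbers vanish outside $V_x\cup V_y\cup V_z$. By (i), $V_x$ is contained in every geodesic from $\bx$ to $\by$ or to $\bz$. If it is non-empty, let $w$ be its element farthest from $\bx$. For any other $u\in V_x$, part (ii) gives $\pi_u(y)=\pi_u(w)=\pi_u(z)$, whence $F_u(y,z)=0$ and $F_u(x,y)=F_u(x,z)$. So each of $V_x,V_y,V_z$ contains at most one exceptional vertex.
\end{proof}

\begin{defn}\label{defn:metric}
If $\bx=\by$, let $d(x,y)$ be the distance in the piece $B_{\bx}$. Otherwise, let
\[
d(x,y)=16\kappa+|\bx\by|+\sum_{u\in V}D_u(x,y),\qquad D_u(x,y)=\begin{cases}d_u(x,y)&\text{if }u\in\{\bx,\by\},\\F_u(x,y)&\text{otherwise.}\end{cases}
\]
\end{defn}

By Lemma~\ref{lem:proj}(i), the terms of the sum vanish off any given geodesic from $\bx$ to $\by$. The function $d$ is symmetric and $G$-invariant, and it is integer-valued if the metrics of the $B_j$ are. For $x\in Z$ and $b\in B_u$, the number
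\[
h_u(x)=d(x,b)-d_u(x,b)\ge0
\]
does not depend on $b$, and it vanishes if $x\in B_u$.

\begin{lem}[Splitting]\label{lem:split}
The function $d$ is a metric on $Z$. If $x\in B_u$, or $y\in B_u$, or $d_u(x,y)\ge20\kappa$, then
\begin{equation}\label{eq:split}
d(x,y)=h_u(x)+d_u(x,y)+h_u(y).
\end{equation}
\end{lem}

\begin{proof}
If $x$ or $y$ lies in $B_u$, then \eqref{eq:split} is the definition of $h_u$. Suppose that $x,y\notin B_u$ and $d_u(x,y)>\kappa$. Fix $b\in B_u$ and a geodesic $\gamma$ from $\bx$ to $\by$; it passes through $u$. For $v\in\gamma$ preceding $u$, Lemma~\ref{lem:proj} gives $D_v(x,y)=D_v(x,b)$ and $D_v(b,y)=0$. The symmetric statement holds for $v$ following $u$, and all three terms vanish for $v\notin\gamma$. Summing,
\begin{equation}\label{eq:split2}
d(x,y)=h_u(x)+h_u(y)+F_u(x,y)-16\kappa.
\end{equation}
This proves \eqref{eq:split}.

It remains to show that $d(x,y)\le d(x,z)+d(z,y)$. If two of the three points lie in one piece $B_u$, then \eqref{eq:split} applies to all three pairs, and the inequality follows from the one for $d_u$. So let $\bx,\by,\bz$ be distinct, and put $u=\bz$. If $d_u(x,y)>\kappa$, then \eqref{eq:split2} and \eqref{eq:F} give
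\[
d(x,y)\le h_u(x)+d_u(x,z)+d_u(z,y)+h_u(y)=d(x,z)+d(z,y).
\]
Otherwise $D_u(x,y)=0$. By \eqref{eq:F} and Lemma~\ref{lem:proj}(iii), the difference $D_v(x,y)-D_v(x,z)-D_v(z,y)$ is then at most $2\kappa$ for $v\in\{\bx,\by\}$, at most $4\kappa$ for other exceptional $v$, and at most $0$ for all remaining $v$. The total is at most $16\kappa$. This is absorbed by the additive constant in Definition~\ref{defn:metric}, which occurs twice in $d(x,z)+d(z,y)$.
\end{proof}

\section{The injective hull of $Z$}\label{sec:hull}

This section is devoted to Theorem~\ref{thm:hull}. After estimating Gromov products in $Z$, we treat the case of injective $B_j$ in two steps. Proposition~\ref{prop:far} shows that a point of $E(Z)$ far from $G$ already belongs to $Z$, and Proposition~\ref{prop:embed} describes the balls of $E(Z)$. The general case follows by replacing $B_j$ with $E(B_j)$.

Throughout, $\lambda=\delta+50\kappa$. Adjacent vertices $g,g'\in G$ of $K$ satisfy $d(g,g')=16\kappa+1\le\lambda$. Likewise $d(g,\iota_u(g))\le\lambda$ if $g$ is adjacent to a cone vertex $u$.

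\subsection{Gromov products}

Write $(x|y)^u_z=\frac12(d_u(x,z)+d_u(y,z)-d_u(x,y))\ge0$.

\begin{lem}\label{lem:gromov}
Let $x,y,z,w\in Z$.
\begin{enumerate}
\item For every $u\in V$ we have $\gp\bx\by\bz+(x|y)^u_z\le(x|y)_z+\lambda$.
\item If $g\in G\cap I(\bx,\by)$, then $\min\{(x|w)_g,(y|w)_g\}\le\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:F}, $d(x,y)$ differs from $|\bx\by|+\sum_uF_u(x,y)$ by at most $20\kappa$. Putting $e_u=\frac12(F_u(x,z)+F_u(y,z)-F_u(x,y))$, we get
\begin{equation}\label{eq:gromov}
\Big|(x|y)_z-\gp\bx\by\bz-\sum_ue_u\Big|\le30\kappa.
\end{equation}
We have $e_u\ge0$ unless $u$ is exceptional. For all $u$, \eqref{eq:F} gives $e_u\ge-2\kappa$ and $e_u\ge(x|y)^u_z-10\kappa$. Since $30\kappa+6\kappa+10\kappa\le\lambda$, part (i) follows.

For (ii), say that $x$ and $w$ \emph{share} $u$ if $F_u(x,g)>0$ and $F_u(w,g)>0$. Such a vertex differs from $g$ and lies in $I(g,\bx)\cap I(g,\bw)$. Suppose that $x$ and $w$ share no vertex. Then for the triple $x,w,g$ we have $e_u=0$ at non-exceptional vertices, and $e_u\le2\kappa$ at exceptional ones because $F$ is $2$-Lipschitz. By \eqref{eq:gromov},
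\begin{equation}\label{eq:noshare}
(x|w)_g\le\gp\bx\bw g+36\kappa.
\end{equation}
The same holds with $y$ in place of $x$. If $w$ shares no vertex with either $x$ or $y$, we conclude by \ref{H2}, as $\gp\bx\by g=0$. Otherwise, say $w$ shares $u$ with $y$. Then $u\in I(g,\by)\setminus\{g\}$, so $g\in I(\bx,u)$ and $u\notin I(\bx,g)$. Thus $d_u(x,g)\le\kappa$, and so $d_u(x,w)>\kappa$. It follows that $u\in I(\bx,\bw)$, and hence $g\in I(\bx,\bw)$. Therefore $x$ and $w$ share no vertex, and \eqref{eq:noshare} gives $(x|w)_g\le36\kappa$.
\end{proof}

\subsection{Points far from the orbit}

Injectivity of the pieces is used only through the following lemma.

\begin{lem}\label{lem:pull}
Suppose that $B_u$ is injective, and let $A\subseteq Z$ be non-empty. Let $\mathcal F$ be the set of $f\in E(Z)$ with $f\ge h_u+10\kappa$ on $A\setminus B_u$. Then there is a $1$-Lipschitz map $\beta\colon\mathcal F\to B_u$ such that $d(\beta(f),x)\le f(x)$ for all $x\in A$.
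\end{lem}

\begin{proof}
Let $f\in\mathcal F$ and $r=f-h_u$. For $x,y\in A$ we have $d_u(x,y)\le r(x)+r(y)$. Indeed, either \eqref{eq:split} applies, or $x,y\notin B_u$ and $d_u(x,y)<20\kappa$. Hence the function
\[
\varphi_f(b)=\inf\{r(x)+d(p,b)\mid x\in A,\ p\in\pi_u(x)\}
\]
lies in $\Delta(B_u)$. Put $\beta(f)=\mathfrak p(\varphi_f)\in E(B_u)=B_u$. This is $1$-Lipschitz in $f$. For $x\in A$ and $p\in\pi_u(x)$ we have $d(\beta(f),p)\le\varphi_f(p)\le r(x)$. So $d(\beta(f),x)=d_u(\beta(f),x)+h_u(x)\le f(x)$.
\end{proof}

As in \cite[Section~4.2]{ov}, we now locate a point along a geodesic and, if it is deep inside a piece, use the Helly property of that piece. Exact splitting gives a conclusion with no additive error.

\begin{prop}\label{prop:far}
Suppose that the $B_j$ are injective. If $f\in E(Z)$ and $f(g)>7\lambda$ for all $g\in G$, then $f\in Z$.
\end{prop}

\begin{proof}
Say that $x\in Z$ is \emph{behind} $g\in G$ if $f(x)\ge d(x,g)+f(g)-2\lambda$. If $g\in G\cap I(\bx,\by)$, then $x$ or $y$ is behind $g$. Indeed, by Lemma~\ref{lem:gromov}(ii), every $w\in Z$ satisfies
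\[
d(g,w)-f(w)\le\max\{f(x)-d(x,g),\,f(y)-d(y,g)\}+2\lambda,
\]
and the supremum of the left hand side is $f(g)$.

We first find a cone vertex $u$ and points $p,q\in B_u$ with
\begin{equation}\label{eq:pq}
f(p)+f(q)\le d(p,q)+9\lambda.
\end{equation}
Choose $y\in Z$ with $f(o)+f(y)\le d(o,y)+\lambda$, and a geodesic $\gamma$ from $o$ to $\by$. As $o$ is behind itself, there is a last vertex $g\in G\cap\gamma$ such that $o$ is behind $g$. Then $f(g)+f(y)\le d(g,y)+3\lambda$. If $\gamma$ has a later vertex in $G$, let $z$ be the first one; then $y$ is behind $z$. Otherwise let $z=y$. In both cases
\[
f(g)+f(z)\le d(g,z)+5\lambda.
\]
Hence $d(g,z)>2\lambda$, so $z$ is neither $g$ nor an element of $G$ adjacent to $g$. Thus $g$ is followed on $\gamma$ by a cone vertex $u$, and $z$ either lies in $B_u$ or is adjacent to $u$. Any $p,q\in B_u$ within distance $\lambda$ of $g,z$, respectively, satisfy \eqref{eq:pq}.

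Now let $w\in Z\setminus B_u$ and $a\in N_u(\bw)$. If both $p$ and $q$ were behind $a$, we would have $f(p)+f(q)>d(p,q)+10\lambda$, contradicting \eqref{eq:pq}. Since $a\in G\cap I(u,\bw)$, it follows that $w$ is behind $a$. Therefore
\[
f(w)>d(w,a)+5\lambda\ge d(w,\iota_u(a))+4\lambda\ge h_u(w)+10\kappa.
\]
Lemma~\ref{lem:pull} with $A=Z$ gives $b\in B_u$ with $d(b,\cdot)\le f$. By minimality, $f=d(b,\cdot)$.
\end{proof}

\subsection{Bounded subsets}\label{ssec:bounded}

In the next three statements we assume that the actions $H_j\acts B_j$ are proper. For $n,\Theta\ge0$ put
\[
\Sigma(n,\Theta)=\{w\in V\mid |ow|\le n\text{ and }d_u(o,w)\le\Theta\text{ for all }u\ne w\}.
\]

\begin{lem}\label{lem:finite}
The sets $\Sigma(n,\Theta)$ are finite, and the action $G\acts Z$ is proper. For each $u$ and $\Theta$, there are finitely many sets $\pi_u(x)$ with $x\notin B_u$ and $d_u(o,x)\le\Theta$.
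\end{lem}

\begin{proof}
Let $g,g'$ be consecutive elements of $G$ on a geodesic from $o$ to $w\in\Sigma(n,\Theta)$. Either $g^{-1}g'\in S$, or they are separated by a cone vertex $u=gH_j$ and $d(b_j,g^{-1}g'b_j)\le d_u(o,w)\le\Theta$. So there are finitely many possibilities for $g^{-1}g'$, and hence for $w$. If $g\in G$ and $d(o,g)\le R$, then $g\in\Sigma(R,R+2\kappa)$ by \eqref{eq:F}, which gives properness. The last assertion holds because, for a cone vertex $u$, bounded subsets of the image of $\iota_u$ are finite.
\end{proof}

Call $A\times A'\subseteq Z\times Z$ a \emph{split rectangle} if there are functions $\alpha\colon A\to\R$ and $\alpha'\colon A'\to\R$ with $d(x,y)=\alpha(x)+\alpha'(y)$ on $A\times A'$. Fix $R\ge0$ and an integer $k>R+\lambda+\delta$, and put
\begin{gather*}
n=k+\delta,\qquad\Theta=2(R+\lambda)+20\kappa,\qquad\Sigma=\Sigma(n,\Theta+\kappa),\\
A_u=B_u\cup\{x\in Z\mid d_u(o,x)>\Theta\},\qquad\Omega=\{(x,y)\in Z\times Z\mid(x|y)_o\le R\}.
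\end{gather*}
The following lemma takes the place of stable intervals. The types in its proof play the role of the cone types in \cite{lang}.

\begin{lem}\label{lem:cover}
The set $\Omega$ is covered by the sets $A_u\times A_u$, $u\in\Sigma$, together with finitely many split rectangles.
\end{lem}

\begin{proof}
Consider first pairs $(x,y)\in\Omega$ with $x\in A_u$ and $y\notin A_u$, where $u\in\Sigma$. By Lemma~\ref{lem:finite}, there are finitely many possibilities for $u$ and $Q=\pi_u(y)$. By Lemma~\ref{lem:gromov}(i), either $x\in B_u$ or $d_u(x,y)\ge d_u(o,x)-2(R+\lambda)\ge20\kappa$. Once $Q$ is fixed, $d_u(x,y)$ is a function of $x$ alone. So by \eqref{eq:split} the pairs with given $u$ and $Q$ lie in one split rectangle.

It remains to cover the pairs $(x,y)\in\Omega$ with $x\in Z_0=Z\setminus\bigcup_{u\in\Sigma}A_u$.

\smallskip\noindent\textbf{Step 1:} \emph{if $x\in Z_0$, then $d_u(o,x)\le\Theta$ whenever $|ou|\le n$, and $|o\bx|>n$.}
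Suppose the first assertion fails, and take a counterexample $u$ with $|ou|$ minimal. Let $v\ne u$ satisfy $d_v(o,u)>\kappa$. By Lemma~\ref{lem:proj}, $v\in I(o,u)$ and $\pi_v(u)=\pi_v(x)$, so $d_v(o,u)\le\Theta$ by minimality. Hence $u\in\Sigma$ and $x\in A_u$, a contradiction. If $|o\bx|\le n$, then the first assertion and Lemma~\ref{lem:proj}(i) give $\bx\in\Sigma$. This is again a contradiction, as $x\in A_{\bx}$.

\smallskip
For $x\in Z_0$ put $\ell_x=|o\bx|-k>0$. For $y\in Z$ with $\gp\bx\by o<k$ put
\[
W(x,y)=\{w\in I(\bx,\by)\mid|\bx w|=\ell_x\}.
\]
Since $|\bx\by|\ge\gp o\by\bx=|o\bx|-\gp\bx\by o>\ell_x$, this set is non-empty and contains neither $\bx$ nor $\by$.

\smallskip\noindent\textbf{Step 2:} $W(x,y)\subseteq\Sigma$.
Let $w\in W(x,y)$. Applying \ref{H1} at $\bx$ gives $|ow|\le k+\delta=n$. Suppose that $d_u(o,w)>\Theta+\kappa$ for some $u\ne w$. We use Lemma~\ref{lem:proj}(i) repeatedly. First, $u\in I(o,w)$, so $d_u(o,x)\le\Theta$ by Step~1, and thus $d_u(w,x)>\kappa$. Hence $u\in I(\bx,w)\subseteq I(\bx,\by)$ and $u\notin I(w,\by)$. This gives $d_u(w,y)\le\kappa$, so $d_u(o,y)>\Theta$ and $u\in I(o,\by)$. Therefore
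\[
2\gp\bx\by o=|o\bx|+|ou|-|\bx u|\ge2(|o\bx|-|\bx u|)\ge2k,
\]
which is a contradiction.

\smallskip
Define the \emph{type} of $x\in Z_0$ to be the set $L_x=\{w\in\Sigma\mid|\bx w|=\ell_x\}$ together with the family $(\pi_w(x))_{w\in\Sigma}$. By Lemma~\ref{lem:finite} there are finitely many types. Let $T$ be the set of points of one type, let $L$ be their common set $L_x$, and let $T'$ be the set of $y$ with $(x,y)\in\Omega$ for some $x\in T$.

\smallskip\noindent\textbf{Step 3:} \emph{for $x\in T$ and $y\in T'$, the set $W(x,y)$ is defined and does not depend on $x$.}
Choose $x'\in T$ with $(x',y)\in\Omega$. The set $L$ is non-empty, since it contains $W(x,o)$. Thus $|\bx\bx'|\le\ell_x+\ell_{x'}$, that is, $\gp\bx{\bx'}o\ge k$. By Lemma~\ref{lem:gromov}(i), $\gp{\bx'}\by o\le R+\lambda<k-\delta$. So \ref{H2} gives $\gp\bx\by o<k$, and $W(x,y)$ is defined. By Step~2 it is a non-empty subset of $L$. Every $w\in L$ satisfies $|w\by|\ge|\bx\by|-\ell_x$, with equality exactly when $w\in W(x,y)$. Hence $W(x,y)$ is the set of points of $L$ nearest to $\by$.

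\smallskip\noindent\textbf{Step 4:} \emph{for each $W\subseteq L$, the pairs $(x,y)\in T\times T'$ with $W(x,y)=W$ form a split rectangle.}
They form a rectangle by Step~3. On it, $|\bx\by|$ is the sum of $\ell_x$ and the distance from $\by$ to $W$. Moreover, $I(\bx,\by)=I_x\sqcup W\sqcup I_y$, where $I_x=\bigcup_{w\in W}I(\bx,w)\setminus W$ and $I_y$ is defined likewise. For $u\in I_x$, the set $N_u(\by)$ consists of the neighbours of $u$ in $I_x\cup W$ that are farther from $\bx$ than $u$ is. So $\sum_{u\in I_x}D_u(x,y)$ depends only on $x$. Symmetrically, $\sum_{u\in I_y}D_u(x,y)$ depends only on $y$. For $u\in W$ the set $\pi_u(x)$ is determined by the type, so $D_u(x,y)$ depends only on $y$. All other terms in Definition~\ref{defn:metric} vanish. As there are finitely many choices of $T$ and $W$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:embed}
If the $B_j$ are injective, then the ball $\mathcal B=\{f\in E(Z)\mid f(o)\le R\}$ embeds isometrically in the $\ell^\infty$-product $\R^M\times\prod_{u\in\Sigma}B_u$ for some $M<\infty$.
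\end{prop}

\begin{proof}
Let $f,f'\in\mathcal B$, and write $e(x,y)=d(x,y)-f(y)-f'(x)$. To each set in the cover from Lemma~\ref{lem:cover} we attach a $1$-Lipschitz coordinate on $\mathcal B$ that bounds $e$ on that set.

For a non-empty split rectangle $A\times A'$, put $c(f)=\sup_{y\in A'}(\alpha'(y)-f(y))$. For $x\in A$ we have $\alpha(x)+c(f)\le f(x)$, so $c$ is finite, and it is clearly $1$-Lipschitz. On $A\times A'$ we get
\[
e(x,y)\le\alpha(x)+c(f)-f'(x)\le c(f)-c(f').
\]
For $u\in\Sigma$ and $x\in A_u\setminus B_u$, \eqref{eq:split} gives $f(x)\ge d(o,x)-R\ge h_u(x)+\Theta-R\ge h_u(x)+10\kappa$. So Lemma~\ref{lem:pull} with $A=A_u$ provides a $1$-Lipschitz map $\beta_u\colon\mathcal B\to B_u$. By the triangle inequality, $e(x,y)\le d(\beta_u(f),\beta_u(f'))$ on $A_u\times A_u$.

Finally, outside $\Omega$ we have $e(x,y)\le2R-2(x|y)_o<0$. By \eqref{eq:dist}, the coordinates $c$ and $\beta_u$ together define an isometric embedding.
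\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
Give $Z$ the metric of Definition~\ref{defn:metric}. Let $\widehat Z$ be the space built in the same way from the actions $H_j\acts E(B_j)$, with the same $b_j$ and $\kappa$. Then $Z\subseteq\widehat Z$ isometrically. We claim that
\begin{equation}\label{eq:tight}
d(x,y)=\sup_{z\in Z}\big(d(z,y)-d(z,x)\big)\qquad\text{for all }x,y\in\widehat Z.
\end{equation}
Let $u=\bx$, and choose $p\in\pi_u(y)$ with $d(x,y)=d(x,p)+h_u(y)$. For $z\in B_u$ we have $d(z,y)\ge d(z,p)+h_u(y)$. Also, \eqref{eq:dist} in $E(B_u)$ gives $d(x,p)=\sup_{z\in B_u}(d(z,p)-d(z,x))$. This proves that the supremum in \eqref{eq:tight} is at least $d(x,y)$, and the reverse inequality is trivial.

By \eqref{eq:tight}, Theorem~\ref{thm:lang}(i) and \eqref{eq:dist}, the map $x\mapsto d(x,\cdot)|_Z$ is an equivariant isometric embedding of $\widehat Z$ in $E(Z)$. We regard it as an inclusion. For $f\in E(Z)$ and $y\in\widehat Z$, \eqref{eq:dist} gives $d(f,y)=\sup_{z\in Z}(d(y,z)-f(z))$. Hence $f\mapsto d(f,\cdot)|_{\widehat Z}$ embeds $E(Z)$ isometrically in $E(\widehat Z)$, fixing $\widehat Z$. Proposition~\ref{prop:far} for $\widehat Z$ now shows that
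\begin{equation}\label{eq:structure}
E(Z)=\widehat Z\cup\{f\in E(Z)\mid d(f,g)\le7\lambda\text{ for some }g\in G\}.
\end{equation}
Thus $G\acts E(Z)$ extends the actions $H_j\acts E(B_j)$. The remaining assertions follow from Lemma~\ref{lem:finite} and from Proposition~\ref{prop:embed} for $\widehat Z$.
\end{proof}

\section{Injectivity and Hellyness}\label{sec:inj}

We now deduce the first two theorems. In the injective case the required space is $E(Z)$. In the Helly case it is the set of integer-valued points of $E(Z)$, that is, the Hellyfication of $Z$ (see \cite[Section~4]{ccgho}); we recall the short proof that this is a Helly graph.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:hull} with $B_j=Y_j$. Part (i) holds for any action extending the given ones.

Suppose that the $Y_j$ are injective, so that $E(Y_j)=Y_j$, and let $X=E(Z)$. Only (iii) needs an argument. Closed balls of $X$ are complete and embed isometrically in proper spaces, so they are compact. If the $Y_j$ are also finite-dimensional, then so is each ball. The group $G$ is countable, because it acts properly. By \eqref{eq:structure}, $X$ is a union of countably many closed sets, each isometric to some $Y_j$ or to the ball of radius $7\lambda$ about $o$. So $X$ is finite-dimensional by the countable sum theorem.

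Suppose now that the $Y_j$ are Helly graphs. The metric of $Z$ is then integer-valued. Let $X\supseteq Z$ be the $G$-invariant set of integer-valued functions in $E(Z)$. Consider $f_i\in X$ and integers $r_i\ge0$ with $d(f_i,f_j)\le r_i+r_j$. The function $\min_i(f_i+r_i)$ lies in $\Delta(Z)$. By Zorn's lemma it dominates a minimal integer-valued element $f$ of $\Delta(Z)$. For each $x$ there is $y$ with $f(x)+f(y)=d(x,y)$, as otherwise $f(x)$ could be lowered by $1$. So $f\in X$, and $d(f,f_i)\le r_i$ for all $i$ by \eqref{eq:dist}. Join the points of $X$ at distance $1$ by edges. The case of two balls shows that the resulting graph metric is $d$, and the general case shows that $X$ is Helly.

Let $f\in X$ lie in a piece $E(B_u)$ of $\widehat Z$. Since $B_u$ is Helly, some $b\in B_u$ satisfies $d(b,\cdot)\le f$ on $B_u$, and then $f=b$ by minimality in $\Delta(B_u)$. Thus $X\cap\widehat Z=Z$, and by \eqref{eq:structure} the action $G\acts X$ extends the given ones. Part (ii) is contained in Theorem~\ref{thm:hull}. Under the assumptions of (iii), the spaces $E(Y_j)$ are proper by Theorem~\ref{thm:hellyproper}. Hence $E(Z)$ is proper as before, and so is its closed subset $X$.
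\end{proof}

The `only if' part of Theorem~\ref{thm:injective} is the injective counterpart of \cite[Theorems~1.3 and~1.4]{ov}, and uses the same idea.

\begin{proof}[Proof of Theorem~\ref{thm:injective}]
The `if' part follows from Theorem~\ref{thm:main}. Conversely, let $G$ act properly and coboundedly on an injective space $X$. Then $G$ is finitely generated and orbit maps are quasi-isometries. Let $O\subseteq X$ be an $H_j$-orbit. Quasi-geodesics in $G$ with given constants and with endpoints in $H_j$ stay uniformly close to $H_j$ \cite[Lemma~4.15]{ds}. So there is $C$ such that every $(1,1)$-quasi-geodesic in $X$ with endpoints in $O$ lies within distance $C$ of $O$.

Extend the inclusion of $O$ to an isometric embedding $E(O)\to X$. For $f\in E(O)$ there are $a,b\in O$ with $f(a)+f(b)\le d(a,b)+1$. The image of $f$ therefore lies on a $(1,1)$-quasi-geodesic from $a$ to $b$, and $d(f,O)\le C$. Thus the natural action of $H_j$ on $E(O)$ is proper and cobounded. If $X$ is proper, then so is $E(O)$.
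\end{proof}

\begin{rmk}
Finiteness of $S$ enters only through Lemma~\ref{lem:finite}. So the existence of the extension in Theorem~\ref{thm:main}, and part (i), hold for any finite hyperbolically embedded collection of subgroups in the sense of \cite{dgo}.
\end{rmk}

\section{Convex bicombings}\label{sec:bicombings}

We first show how to make a conical bicombing consistent, which proves Theorem~\ref{thm:consistent}. We then apply the construction to $E(Z)$. The action on $E(Z)$ need not be cobounded, but \eqref{eq:structure} will show that a bounded neighbourhood of $Z$ is convex.

\subsection{From conical to consistent}\label{ssec:consistent}

Let $X$ be a complete metric space with a \emph{system of means}. By this we mean maps $\mu_t\colon X\times X\to X$, $0<t<1$, such that
\[
\mu_t(x,x)=x,\qquad d(\mu_t(x,y),\mu_t(x',y'))\le(1-t)\,d(x,x')+t\,d(y,y').
\]
A conical bicombing is an example. As in \cite{dl,basso}, we obtain new geodesics as fixed points of an averaging procedure. The additional idea is to average over many scales at once, with each scale contributing the same variance. Passing to a subsegment then shifts the range of scales, which affects only a small proportion of the total variance.

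We start with a known symmetrisation (see \cite{bm}). Iterate the map $(x,y)\mapsto(\mu_{1/2}(x,y),\mu_{1/2}(y,x))$. Both new points are midpoints of $x$ and $y$, and $d(\mu_{1/2}(x,y),z)\le\frac12(d(x,z)+d(y,z))$ for all $z$. So each step at least halves the distance between the two points, and they converge to a common limit $\md(x,y)$. The map $\md$ is symmetric and satisfies the conditions imposed on $\mu_{1/2}$. In particular $X$ has midpoints, and so is geodesic.

Fix an integer $n\ge1$ and put
\[
q=2^{1/n!},\qquad N=n\cdot n!,\qquad\theta=q^{-2},\qquad w_k=(1-\theta)\theta^k,\qquad\tau_k=q^{k-N}/n.
\]
Given a curve $\gamma$, a parameter $s$ and \emph{steps} $\xi=(\xi_0,\dots,\xi_{L-1})$, define $M(\gamma,s;\xi)=z_0$ by the recursion
\[
z_L=\gamma(s),\qquad z_k=\mu_\theta\big(\md(\gamma(s-\xi_k),\gamma(s+\xi_k)),\,z_{k+1}\big).
\]
For two curves $\gamma,\gamma'$ and $U(s,t)=d(\gamma(s),\gamma'(t))$, induction gives
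\begin{equation}\label{eq:M}
d\big(M(\gamma,s;\xi),M(\gamma',t;\zeta)\big)\le\theta^LU(s,t)+\sum_{k<L}\frac{w_k}2\big(U(s-\xi_k,t-\zeta_k)+U(s+\xi_k,t+\zeta_k)\big).
\end{equation}
The coefficients on the right sum to $1$. For $\gamma\colon[0,1]\to X$ let
\[
(T\gamma)(s)=M\big(\gamma,s;(\tau_0(s),\dots,\tau_{N-1}(s))\big),\qquad\text{where }\tau_k(s)=\min\{\tau_k,s,1-s\}.
\]

\begin{lem}\label{lem:fixed}
For all $x,y\in X$, exactly one constant speed geodesic $\sigma^n_{xy}\colon[0,1]\to X$ from $x$ to $y$ is fixed by $T$. The bicombing $\sigma^n$ is conical, reversible, and equivariant under the isometries preserving $\mu$. If a closed set $A\subseteq X$ is stable under all $\mu_t$, then it contains $\sigma^n_{xy}$ for all $x,y\in A$.
\end{lem}

\begin{proof}
The constant speed geodesics from $x$ to $y$ are precisely the $d(x,y)$-Lipschitz curves with these endpoints. The functions $s\mapsto s\pm\tau_k(s)$ are non-decreasing and have average $s$. So by \eqref{eq:M}, $T$ preserves this set of curves.

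For a function $v$ on $[0,1]$ put
\[
(Pv)(s)=\theta^Nv(s)+\sum_{k<N}\frac{w_k}2\big(v(s-\tau_k(s))+v(s+\tau_k(s))\big).
\]
The linear operator $P$ is monotone and fixes affine functions. By \eqref{eq:M}, $d(T\gamma,T\gamma')\le P\,d(\gamma,\gamma')$ pointwise. Let $\nu(s)=\sqrt{s(1-s)}$. The ratio $P\nu/\nu$ is continuous on $(0,1)$, and it is less than $1$ by strict concavity. At both endpoints it tends to $\theta^N+(1-\theta^N)/\sqrt2<1$. Hence $P\nu\le c\nu$ for some $c<1$. So $T$ is a strict contraction of the set of geodesics from $x$ to $y$, with the complete metric $\sup_{0<s<1}d(\gamma(s),\gamma'(s))/\nu(s)$. This gives existence and uniqueness.

Uniqueness implies reversibility and equivariance. It also implies the last assertion, since the construction can be carried out inside $A$. Finally, the function
\[
v(s)=d(\sigma^n_{xy}(s),\sigma^n_{x'y'}(s))-(1-s)\,d(x,x')-s\,d(y,y')
\]
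is Lipschitz, vanishes at $0$ and $1$, and satisfies $v\le Pv$. Thus $v\le C\nu$ for some $C\geq0$, and $v\le P^iv\le Cc^i\nu$ for all $i$. So $v\le0$, and $\sigma^n$ is conical.
\end{proof}

The proof of the next lemma uses doubling of variables, a device from the theory of viscosity solutions \cite{cil}.

\begin{lem}\label{lem:almost}
Let $0\le a<b\le1$ with $b-a=2^{-r}$ for a rational $r>0$, and let $\varepsilon>0$. Then for all sufficiently large $n$ the following holds. If $\gamma=\sigma^n_{xy}$, then
\[
d\Big(\gamma(s),\,\sigma^n_{\gamma(a)\gamma(b)}\big(\tfrac{s-a}{b-a}\big)\Big)\le\big(2\varepsilon+\tfrac2n\big)\,d(x,y)\qquad\text{for all }s\in[a,b].
\]
\end{lem}

\begin{proof}
Take $n>\max\{r,2r/\varepsilon^2\}$ so large that $j=r\cdot n!$ is an integer. Then $b-a=q^{-j}$, $j<N$ and $2j<\varepsilon^2N$. We may assume that $x\ne y$ and, after rescaling, that $d(x,y)=1$. Put $\gamma'(t)=\sigma^n_{\gamma(a)\gamma(b)}(\frac{t-a}{b-a})$ and $U(s,t)=d(\gamma(s),\gamma'(t))$ for $s,t\in[a,b]$. The function $U$ is $1$-Lipschitz in each variable, and $U(a,a)=U(b,b)=0$. Let $(s,t)\in[a,b]^2$ be a point at which
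\[
\Phi(s,t)=U(s,t)-\frac{(s-t)^2}\varepsilon+\varepsilon s^2
\]
is maximal. Comparison with $(s,s)$ gives $|s-t|\le\varepsilon$.

Suppose that $s,t\in[a+\frac1n,b-\frac1n]$. As $\tau_k\le\frac1n$ for $k<N$, no step is truncated in the fixed point equations for $\gamma(s)$ and $\gamma'(t)$. Thus
\[
\gamma(s)=M\big(\gamma,s;(\tau_0,\dots,\tau_{N-1})\big),\qquad\gamma'(t)=M\big(\gamma',t;(\tau_{-j},\dots,\tau_{N-1-j})\big).
\]
Since $\mu_\theta(p,p)=\md(p,p)=p$, these equations remain true if we insert $j$ zeros at the start of the first list of steps and $j$ zeros at the end of the second. Call the resulting lists $\xi$ and $\zeta$; both have length $N+j$. For $j\le k<N$ we have $\xi_k=\zeta_k=\tau_{k-j}$. For the other $2j$ indices, one of $\xi_k,\zeta_k$ is $\tau_{k-j}$ and the other is $0$. The number $c_0=w_k\tau_{k-j}^2>0$ does not depend on $k$.

The left hand side of \eqref{eq:M} now equals $U(s,t)$. Average $\Phi$ over the points appearing on the right hand side of \eqref{eq:M}, with the same coefficients. All these points lie in $[a,b]^2$. The linear terms in $\xi_k$ and $\zeta_k$ cancel, so the average exceeds $\Phi(s,t)$ by at least
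\[
\varepsilon\sum_kw_k\xi_k^2-\frac1\varepsilon\sum_kw_k(\xi_k-\zeta_k)^2=c_0\Big(\varepsilon N-\frac{2j}\varepsilon\Big)>0.
\]
This contradicts maximality.

Hence $s$ or $t$ is within $\frac1n$ of $a$ or $b$, and so $U(s,t)\le\frac2n+\varepsilon$. For every $s'\in[a,b]$ we conclude that $U(s',s')\le\Phi(s',s')\le\Phi(s,t)\le\frac2n+2\varepsilon$.
\end{proof}

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. The \emph{ultrapower} $X^\omega$ is the space of bounded sequences $[x_n]$ in $X$ with the distance $\lim_\omega d(x_n,y_n)$, where sequences at distance $0$ are identified. It is complete and contains $X$, and it equals $X$ if $X$ is proper.

\begin{prop}\label{prop:ultra}
The formula $\sigma_{[x_n][y_n]}(t)=[\sigma^n_{x_ny_n}(t)]$ defines a reversible, consistent, convex bicombing on $X^\omega$. It is equivariant under the isometries of $X$ that preserve $\mu$.
\end{prop}

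\begin{proof}
By Lemma~\ref{lem:fixed}, $\sigma$ is a well-defined, conical, reversible and equivariant bicombing. By Lemma~\ref{lem:almost}, it is consistent on each interval $[a,b]$ whose length is $2^{-r}$ for a rational $r>0$. Such intervals are dense, and conical bicombings are continuous. So $\sigma$ is consistent, and therefore convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:consistent}]
A proper space $X$ is complete and equal to $X^\omega$. Apply Proposition~\ref{prop:ultra} to the means given by the conical bicombing.
\end{proof}

\subsection{Truncating the hull}

Let the $B_j$ be as in Theorem~\ref{thm:bicombing}, and let $X=E(Z)$. The given bicombings induce a $G$-equivariant family of conical bicombings $\sigma^u$ on the pieces $B_u$. Basso \cite[Theorem~1.2]{basso} showed that a reversible conical bicombing extends to the injective hull. The form of the metric on $Z$ lets us do the same for all pieces at once.

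\begin{lem}\label{lem:means}
There is a $G$-equivariant system of means on $X$ with $\mu_t(a,b)=\sigma^u_{ab}(t)$ for all $u\in V$ and $a,b\in B_u$.
\end{lem}

\begin{proof}
Fix $t$, and give $X\times X$ the metric $d_t((x,y),(x',y'))=(1-t)d(x,x')+t\,d(y,y')$. Let $\mathcal D$ be the union of the diagonal and the sets $B_u\times B_u$. The values of $\mu_t$ on $\mathcal D$ are prescribed, and we claim that $\mu_t\colon\mathcal D\to X$ is $1$-Lipschitz.

Call a function $\varphi$ on $B_u$ \emph{convex} if $\varphi(\sigma^u_{ab}(t))\le(1-t)\varphi(a)+t\varphi(b)$ for all $a,b\in B_u$. Distance functions to points of $B_u$ are convex. Hence so are $d_u(\cdot,z)$ and $d(\cdot,z)=d_u(\cdot,z)+h_u(z)$ for $z\in Z$. By Theorem~\ref{thm:lang}(i), every $f\in X$ is then convex on $B_u$. This is the Lipschitz condition between $(a,b)\in B_u\times B_u$ and $(f,f)$. For $u\ne v$, $a\in B_u$ and $a'\in B_v$, Definition~\ref{defn:metric} shows that $d(a,a')-d_u(a,v)-d_v(a',u)$ depends only on $u$ and $v$. So the condition between $B_u\times B_u$ and $B_v\times B_v$ follows from convexity of $d_u(\cdot,v)$ and $d_v(\cdot,u)$. Within $B_u\times B_u$ it is the conical inequality, and on the diagonal it is trivial. This proves the claim.

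For $\xi\in X\times X$, the function $\varphi_\xi=\inf_{\eta\in\mathcal D}\big(d_t(\xi,\eta)+d(\mu_t(\eta),\cdot)\big)$ lies in $\Delta(X)$, by the claim. It is $1$-Lipschitz in $\xi$, and it equals $d(\mu_t(\xi),\cdot)$ if $\xi\in\mathcal D$. So $\mu_t(\xi)=\mathfrak p(\varphi_\xi)\in E(X)=X$ is the required equivariant extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bicombing}]
Apply Section~\ref{ssec:consistent} to the means from Lemma~\ref{lem:means}, and let $\sigma$ be the resulting bicombing on $X^\omega$. Put
\[
\psi([f_n])=\lim\nolimits_\omega d(f_n,Z),\qquad X'=\{f\in X^\omega\mid\psi(f)\le8\lambda\}.
\]
The set $X'$ is closed and $G$-invariant, and the action on it is proper by Theorem~\ref{thm:hull}. The actions $H_j\acts B_j$ are cobounded, so $Z$ lies within some distance $C$ of $G$. If $[f_n]\in X'$, then for $\omega$-almost all $n$ there is $g_n\in G$ with $d(f_n,g_n)\le8\lambda+C+1$. By properness the $g_n$ take finitely many values, so they are $\omega$-almost constant. Thus $G\acts X'$ is cobounded.

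We claim that $\sigma$ restricts to $X'$. Let $\gamma$ be a geodesic of $\sigma$ with endpoints in $X'$, and suppose that $\gamma(t_0)=[f_n]\notin X'$. By \eqref{eq:structure}, for $\omega$-almost all $n$ the point $f_n$ lies in a piece $E(B_{u_n})$ of $\widehat Z$. Put $\chi([f_n'])=\lim_\omega d(f_n',B_{u_n})$. Each $B_u$ is complete and stable under the means, so by Lemma~\ref{lem:fixed},
\[
d(\sigma^n_{xy}(t),B_u)\le(1-t)\,d(x,B_u)+t\,d(y,B_u)\qquad\text{for all }x,y\in X.
\]
Since $\sigma$ is consistent, $\chi\circ\gamma$ is convex.

Let $[f_n']$ be within distance $\frac12$ of $[f_n]$. For $\omega$-almost all $n$ we have $d(f_n',Z)>7\lambda$, so $f_n'\in\widehat Z$. Distinct pieces are more than $1$ apart, so in fact $f_n'\in E(B_{u_n})$ for $\omega$-almost all $n$. On $E(B_u)$ we have $d(\cdot,Z)=d(\cdot,B_u)$, by \eqref{eq:split} and because $\pi_u(z)\subseteq B_u$ for all $z\in Z$. Hence $\psi=\chi$ near $\gamma(t_0)$.

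The continuous function $\psi\circ\gamma$ is therefore locally convex wherever it exceeds $8\lambda$. On a maximal interval where it exceeds $8\lambda$, it would be convex and equal to $8\lambda$ at both ends, which is impossible. So $\gamma\subseteq X'$, and $X'$ is the required space.

If the $E(B_j)$ are proper (respectively, proper and finite-dimensional), then so is $X$, exactly as in the proof of Theorem~\ref{thm:main}. In this case $X'$ is a closed subset of $X^\omega=X$, and has the same properties.

Finally, a finitely generated virtually abelian group acts geometrically on some Euclidean space $\R^r$, with finite linear part. Let $B$ be $\R^r$ with a polyhedral norm invariant under the linear part. Straight segments form an equivariant conical bicombing on $B$. The facets of the unit ball define an isometric embedding of $B$ in the injective space $(\R^M,\|\cdot\|_\infty)$ for some $M$. By Theorem~\ref{thm:lang}(iii), $E(B)$ is proper and finite-dimensional. This proves the last assertion.
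\end{proof}

\end{document}
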